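\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbf B}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\title{Semi-ampleness of pluricanonical direct images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a family of klt good minimal models over a smooth projective
variety of any dimension, the $m$-th pluricanonical direct image is, up to a
finite cover, the pull-back of an ample vector bundle, for every $m\ge 2$. As a
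consequence, the pluricanonical version of Fujita's semi-ampleness question has
a positive answer for smooth morphisms whose fibres admit good minimal models.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon X\to Y$ be a surjective morphism with connected fibres between
smooth complex projective varieties. Much of what is known about the variation
of the fibres of $f$ comes from the positivity of the sheaves
$f_*\omega_{X/Y}^{\otimes m}$. Fujita showed that $f_*\omega_{X/Y}$ is nef if
$Y$ is a curve \cite{Fujita78}, and Viehweg showed that all these sheaves are
weakly positive over any base \cite{Viehweg83}. They are nef vector bundles if
$f$ is weakly semi-stable and its general fibre admits a good minimal model
\cite{Fujino16}. These results only produce sections after twisting by an ample
divisor on $Y$. Fujita asked whether the twist is unnecessary, i.e. whether
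$f_*\omega_{X/Y}$ is semi-ample (see the list of problems in \cite{Ueno83}).
Catanese and Dettweiler showed that it need not be \cite{CD17}.

More positivity is available if $m\ge 2$. If $Y$ is a curve, then
$f_*\omega_{X/Y}^{\otimes m}$ is ample as soon as its degree is positive
\cite{EV90}. Over a base of higher dimension, it is ample for effectively
parametrised families of canonically polarised manifolds
\cite{Berndtsson11,Schumacher12}, and it is big for stable families of maximal
variation with klt general fibre, provided that $m$ is sufficiently divisible
\cite{KP17} (see also \cite{Kollar90}). For families of Calabi--Yau varieties it
has rank at most one, and its semi-ampleness follows from \cite{BFMT25}. In
general, it is the direct sum of a flat bundle and a generically ample sheaf
\cite{LS24} (see also \cite{FX26} for a recent metric approach to positivity).

The purpose of this paper is to answer Fujita's question for every $m\ge 2$ and
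for families with klt fibres. There is no restriction on the dimension of the
base, on the Kodaira dimension of the fibres or on their variation. In the
smooth case, we have:

\begin{theorem}\label{t_smooth}
Let $f\colon X\to Y$ be a smooth morphism with connected fibres between smooth
projective varieties, whose very general fibre admits a good minimal model. Let
$m\ge 2$ be an integer such that $f_*\omega_{X/Y}^{\otimes m}\ne 0$.

Then
\begin{enumerate}
\item $f_*\omega_{X/Y}^{\otimes m}$ is semi-ample; and
\item $f_*\omega_{X/Y}^{\otimes m}$ is ample if and only if $Y$ contains no
curve over which $f$ is birationally isotrivial.
\end{enumerate}
\end{theorem}

Proofs of abundance and non-vanishing have recently been announced
\cite{OpenAI26}. We do not use them, and we keep the existence of a good minimal
model as a hypothesis.

Theorem \ref{t_smooth} follows from a structure theorem which allows boundaries
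and degenerate fibres. We refer to Section \ref{s_prelim} for the terminology.

\begin{theorem}\label{t_main}
Let $f\colon (X,\Delta)\to Y$ be a locally stable family over a smooth
projective variety, such that $K_{X/Y}+\Delta$ is $f$-semi-ample. Assume that
the locus $U\subset Y$ of klt fibres is not empty. Let $m\ge 2$ be an integer
such that $m\Delta$ is integral and
\[
E_m:=f_*\OO_X(m(K_{X/Y}+\Delta))\neq 0.
\]

Then $E_m$ is locally free, and there exist surjective morphisms of normal
projective varieties
\[
\begin{tikzcd}
Y & Y' \arrow[l, "\tau"'] \arrow[r, "h"] & T
\end{tikzcd}
\]
with $\tau$ finite, and a nef vector bundle $\mathcal E$ on $T$ such that
\begin{enumerate}
\item $\tau^*E_m\simeq h^*\mathcal E$; and
\item $\mathcal E$ is ample over an open set containing $h(\tau^{-1}(U))$.
\end{enumerate}
In particular, $E_m$ is semi-ample over $U$. If all the fibres are klt, then
$\mathcal E$ is ample and $E_m$ is semi-ample.
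\end{theorem}

Along the way, we obtain the corresponding statement on the total space.

\begin{theorem}\label{t_divisor}
Let $f\colon (X,\Delta)\to Y$ and $U$ be as in Theorem \ref{t_main}.

Then the stable base locus of $K_{X/Y}+\Delta$ is disjoint from $f^{-1}(U)$. In
particular, if all the fibres are klt then $K_{X/Y}+\Delta$ is semi-ample.
\end{theorem}

These results are sharp. Theorem \ref{t_main} fails for $m=1$, and Keel showed
that the relative canonical divisor of a family of stable curves need not be
semi-ample \cite[Section 3]{Keel99} (see also \cite[Section 5.4]{ACSS21}). By
extending his computation to non-separating nodes, we show that if $Y$ maps onto
the moduli space of stable curves of genus $g\ge 3$, then $U$ is exactly the
locus over which $E_m$ is semi-ample (cf. Proposition \ref{p_curves}). We do not
determine the base locus inside the non-klt fibres of an arbitrary family.

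\medskip

The proof has two main steps. The first deals with fibres which are not of log
general type. The relative canonical model $Z\to Y$ carries a moduli part, which
is b-semi-ample by a theorem of Bakker, Filipazzi, Mauri and Tsimerman
\cite{BFMT25}. We cannot replace it by a general member of its linear system,
because every member may contain a fibre of $Z\to Y$. We use instead the
universal member, and this turns $Z\times\PP^n\to Y$ into a stable family (cf.
Proposition \ref{p_stable}). Remembering the whole linear system is close in
spirit to the quasimaps used by Hashizume and Hattori for Calabi--Yau fibrations
over curves \cite{HH25} (see also \cite{Hattori26}).

The moduli theory of stable families only sees $E_N$ for sufficiently divisible
$N$. In the second step we recover the small values of $m$. The power map
$E_m\to E_N$ is finite, and we show that this forces $E_m$ to descend, up to
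finite covers, whenever $E_N$ does (cf. Proposition \ref{p_descent}). Here we
use a classifying map to a quotient by a general linear group, as in Koll\'ar's
Ampleness Lemma \cite{Kollar90}. The positivity of the resulting bundle follows
from Viehweg's fibre product method.

\section{Preliminaries}\label{s_prelim}

All varieties are defined over $\CC$ and all boundaries have rational
coefficients. Our terminology for singularities of pairs is that of \cite{KM98}
and \cite{Kollar23}.

\subsection{Base loci}
Given a $\QQ$-Cartier divisor $\xi$ on a projective variety, $\BB(\xi)$ denotes
its stable base locus and $\BB_+(\xi)$ its augmented base locus. Let $E$ be a
vector bundle on a projective variety $Y$, let $\PP(E)$ be the bundle of its
one-dimensional quotients and let $\xi_E$ be the tautological class. Given an
open set $V\subset Y$, we say that $E$ is {\bf semi-ample over $V$} (resp.
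{\bf ample over $V$}) if $\BB(\xi_E)$ (resp. $\BB_+(\xi_E)$) is disjoint from
the preimage of $V$. If $V=Y$, these are the usual notions of semi-ampleness and
ampleness.

\begin{lemma}\label{l_norm}
Let $\phi\colon X'\to X$ be a surjective morphism of normal projective varieties
and let $\xi$ be a $\QQ$-Cartier divisor on $X$.

Then $\BB(\phi^*\xi)=\phi^{-1}(\BB(\xi))$.
\end{lemma}

\begin{proof}
The inclusion $\subset$ is clear. By Stein factorisation, we may assume that
$\phi$ is finite. Since $X$ is normal, a section $s$ of $k\phi^*\xi$ satisfies
an equation $s^r+a_1s^{r-1}+\dots+a_r=0$ with $a_i\in H^0(X,ik\xi)$. If
$s(x)\ne0$ then $a_i(\phi(x))\neq 0$ for some $i$.
\end{proof}

\begin{lemma}\label{l_null}
Let $\psi\colon X\to T$ be a morphism of projective varieties, let
$T^\circ\subset T$ be an open set and let $H$ be an ample $\QQ$-divisor on $T$.
Let $\xi$ be a nef and $\psi$-ample $\QQ$-divisor. Assume that, for every
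subvariety $S\subset X$ which meets $\psi^{-1}(T^\circ)$, there exists
$\epsilon>0$ such that $(\xi-\epsilon\psi^*H)|_S$ is pseudo-effective.

Then $\BB_+(\xi)$ is disjoint from $\psi^{-1}(T^\circ)$.
\end{lemma}

\begin{proof}
For $c\gg 0$, the divisor $\xi+c\psi^*H$ is ample. As $\xi$ is a convex
combination of this divisor and $\xi-\epsilon\psi^*H$, it is big on every such
$S$. By \cite[Theorem 1.4]{Birkar17}, the augmented base locus of a nef divisor
is the union of the subvarieties on which it is not big.
\end{proof}

\subsection{Locally stable families}\label{s_families}

\begin{definition}
A {\bf locally stable family} $f\colon (X,\Delta)\to Y$ over a normal variety
consists of a flat projective morphism with connected fibres and a $\QQ$-divisor
$\Delta\ge 0$ such that
\begin{enumerate}
\item the support of $\Delta$ contains no generic point, and no singular point
of codimension one, of any fibre;
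\item $K_{X/Y}+\Delta$ is $\QQ$-Cartier; and
\item every fibre $(X_y,\Delta_y)$ is slc.
\end{enumerate}
It is {\bf stable} if $K_{X/Y}+\Delta$ is $f$-ample.
\end{definition}

These conditions are preserved by base change and by fibre products over $Y$,
and the locus of klt fibres is open. We will use the following form of
adjunction and its inversion \cite[Theorem 4.54 and Corollary 4.55]{Kollar23}.

\begin{theorem}\label{t_criterion}
Let $(X,\Delta)$ be a normal pair with $\Delta\ge0$ and let $f\colon X\to Y$ be
a flat projective morphism with connected fibres onto a smooth variety. Let
$y\in Y$ be a closed point and let $\Sigma$ be a reduced snc divisor, defined
near $y$, of which $y$ is a stratum.

Then $f$ is locally stable over a neighbourhood of $y$ if and only if
$(X,\Delta+f^*\Sigma)$ is log canonical around $X_y$.
\end{theorem}

Suppose that $f$ is locally stable, that $Y$ is smooth and that the general
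fibre is klt. Then $X$ is $S_2$ and $f$ is smooth in codimension one, so that
$X$ is normal. Theorem \ref{t_criterion} implies that every log canonical centre
of $(X,\Delta)$ dominates $Y$. Thus, $(X,\Delta)$ is klt.

For brevity, we call $f\colon (X,\Delta)\to Y$ a {\bf good family} if it is
locally stable, $Y$ is smooth and projective, the general fibre is klt and
$K_{X/Y}+\Delta$ is $f$-semi-ample. In this case, $U$ denotes the locus of klt
fibres and we write
\[
L:=K_{X/Y}+\Delta\qquad\text{and}\qquad E_m:=f_*\OO_X(mL)
\]
for any $m\ge1$ such that $m\Delta$ is integral. Note that $mL$ need not be
Cartier.

\begin{lemma}\label{l_basechange}
Let $f\colon (X,\Delta)\to Y$ be a good family and let $m\ge 1$ be such that
$m\Delta$ is integral.

Then
\begin{enumerate}
\item $\OO_X(mL)$ is flat over $Y$ and Cohen--Macaulay on each fibre;
\item $E_m$ is locally free, with fibre $H^0(X_y,\OO_X(mL)|_{X_y})$ at $y$;
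\item if $\nu\colon \tilde Y\to Y$ is a morphism from a smooth projective
variety whose image meets $U$, then the base change of $f$ is a good family
whose $m$-th direct image is $\nu^*E_m$; and
\item the $s$-fold fibre product of $f$ is a good family whose $m$-th direct
image is $E_m^{\otimes s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(X,\Delta)$ is klt, $\OO_X(mL)$ is Cohen--Macaulay
\cite[Corollary 5.25]{KM98}. As $f$ is equidimensional and $Y$ is smooth, (1)
follows.

The families in (3) and (4) are good. By (1), the pull-back of $\OO_X(mL)$ in
(3), and its $s$-fold external tensor product in (4), are Cohen--Macaulay, and
hence reflexive. They agree with the $m$-th relative log canonical sheaf on the
locus where the morphism is smooth, and therefore everywhere. Thus, (3) and (4)
follow from (2), by cohomology and base change and the K\"unneth formula.

We now prove (2). Let $C\subset Y$ be a smooth curve through $y$ and a general
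point, and let $f_C\colon (X_C,\Delta_C)\to C$ be the restricted family. Since
$L$ is $f$-semi-ample, there is a klt pair $(X_C,\Delta')$ such that
$mL|_{X_C}\sim_{\QQ,f_C}K_{X_C}+\Delta'$. By \cite[Theorem 10.19]{Kollar95}, the
sheaf $R^1f_{C*}\OO_{X_C}(mL)$ is torsion free. Hence, all the sections on a
fibre extend locally over $C$, and their dimension at $y$ is equal to their
dimension at a general point of $Y$. We conclude by Grauert's theorem.
\end{proof}

\subsection{Stable families}
A stable family has {\bf finite moduli map} if each fibre is isomorphic to only
finitely many other fibres. It has {\bf maximal variation} if this holds over a
dense open subset of the base.

\begin{theorem}\label{t_ksba}
Let $q\colon (W,\Gamma)\to Y$ be a stable family over a normal projective
variety.

Then
\begin{enumerate}
\item $K_{W/Y}+\Gamma$ is nef;
\item there exist surjective morphisms $\tau_1\colon Y_1\to Y$ and
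$h_1\colon Y_1\to T_1$ of normal projective varieties, with $\tau_1$ finite, and
a stable family over $T_1$ with finite moduli map, whose pull-back to $Y_1$ is
isomorphic to that of $q$; and
\item if $q$ has maximal variation and klt general fibre, then
$\mathcal G:=q_*\OO_W(N(K_{W/Y}+\Gamma))$ is big for sufficiently divisible $N$,
i.e. for any Cartier divisor $H$ there exists $a>0$ such that
$\Sym^a\mathcal G\otimes\OO_Y(-H)$ is generically generated by global sections.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) follows from \cite[Theorem 1.11]{Fujino18} and (3) is
\cite[Theorem 8.1]{KP17}. By \cite[Theorem 8.2]{Kollar23} (see also
\cite[Section 6]{KP17}), $q$ is induced by a morphism to a proper
Deligne--Mumford moduli stack $\mathcal M$ with projective coarse space. There
is a finite surjective morphism $T_0\to\mathcal M$ from a scheme
\cite[Theorem 2.7]{EHKV01}. For (2), let $Y_1$ be the normalisation of a
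component of $Y\times_{\mathcal M}T_0$ which dominates $Y$, and let $T_1$ be the
normalisation of its image in $T_0$.
\end{proof}

\subsection{The canonical bundle formula}

\begin{theorem}\label{t_cbf}
Let $(X,\Delta)$ be a projective klt pair with $\Delta\ge 0$ and let
$g\colon X\to Z$ be a morphism onto a normal projective variety such that
$g_*\OO_X=\OO_Z$ and $K_X+\Delta\sim_\QQ g^*D$.

Then there exist a projective resolution $\pi\colon Z'\to Z$ and $\QQ$-divisors
$B'$ and $M'$ on $Z'$ such that
\begin{enumerate}
\item $\pi^*D\sim_\QQ K_{Z'}+B'+M'$ and $\pi_*B'\ge 0$;
\item if $G$ is a $\QQ$-Cartier divisor on an open subset of $Z$, over which
$(X,\Delta+g^*G)$ is log canonical, then $(Z',B'+\pi^*G)$ is sub-log canonical
over the same subset; and
\item $M'$ is semi-ample.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B'$ and $M'$ be the discriminant and the moduli part on a sufficiently high
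model. Then (1) and (2) follow from \cite[Theorems 0.2 and 3.1]{Ambro04}, and
(3) is the b-semi-ampleness theorem of \cite{BFMT25} (see also \cite{HLS26}).
\end{proof}

Note that (3) is trivial if $g$ is birational. Thus, our results do not depend
on \cite{BFMT25} when the fibres are of log general type.

\section{Descent of pluricanonical direct images}

In this section we construct the variety $T$ of Theorem \ref{t_main}, and we
prove the estimate which will give the positivity of $\mathcal E$.

\subsection{The stable family associated to a good family}

\begin{proposition}\label{p_stable}
Let $f\colon (X,\Delta)\to Y$ be a good family. Let $g\colon X\to Z$ be the
contraction over $Y$ defined by $L$, and write $L\sim_\QQ g^*L_Z$.

Then there exist positive integers $n$ and $\ell$ and a $\QQ$-divisor $\Gamma$
on $W:=Z\times\PP^n$ such that
\begin{enumerate}
\item the induced morphism $q\colon (W,\Gamma)\to Y$ is a stable family;
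\item $K_{W/Y}+\Gamma\sim_\QQ \mathrm{pr}_1^*L_Z+\frac1\ell\mathrm{pr}_2^*\Lambda$,
where $\Lambda$ is a hyperplane; and
\item $(W_y,\Gamma_y)$ is klt for every $y\in U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p\colon Z\to Y$ be the induced morphism. Then $L_Z$ is $p$-ample and, by
Lemma \ref{l_basechange}, $p$ is flat. We apply Theorem \ref{t_cbf} with
$D=L_Z+p^*K_Y$. Pick $\ell\ge2$ and $n\ge 1$, together with sections
$s_0,\dots,s_n$ of $\ell M'$ without common zeroes. They need not be linearly
independent. Let
\[
\mathcal D:=\Big\{\sum s_ix_i=0\Big\}\subset Z'\times\PP^n
\qquad\text{and}\qquad
R:=\frac1\ell\mathcal D+\frac14 (Z'\times\Theta),
\]
where $\Theta\subset \PP^n$ is a smooth hypersurface of degree $4(n+1)$. Let
$\Gamma':=R+B'\times\PP^n$ and let $\Gamma\ge 0$ be its push-forward to $W$. We
have
\[
K_{Z'\times\PP^n}+\Gamma'\sim_\QQ
\mathrm{pr}_1^*\pi^*D+\frac1\ell\mathrm{pr}_2^*\Lambda .
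\]
The right hand side is pulled back from $W$. Thus, (2) holds and $(W,\Gamma)$ is
crepant to $(Z'\times\PP^n,\Gamma')$.

Fix $y\in Y$ and $\Sigma$ as in Theorem \ref{t_criterion}, and shrink $Y$ around
$y$. By (2) of Theorem \ref{t_cbf}, the pair $(Z',B'+\pi^*p^*\Sigma)$ is sub-log
canonical. Let $(Z'',B'')$ be its crepant pull-back to a log resolution and let
$R''$ be the pull-back of $R$ to $Z''\times\PP^n$. The divisor $\mathcal D$ cuts
a hyperplane on each fibre of $Z'\times\PP^n\to Z'$. Hence, the restriction of
$\frac43R''$ to each fibre of $Z''\times\PP^n\to Z''$ has multiplicity at most
one at every point, and so it defines a log canonical pair. By Theorem
\ref{t_criterion}, applied over $Z''$, it follows that
\begin{equation}\label{e_slack}
\big(Z''\times\PP^n,\ \tfrac43R''+B''\times\PP^n\big)
\quad\text{is sub-log canonical.}
\end{equation}
In particular, $(W,\Gamma+q^*\Sigma)$ is log canonical. Together with (2) and
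Theorem \ref{t_criterion}, this implies (1).

We now prove (3). Assume that $y\in U$. Then $Z_y=g(X_y)$ is irreducible and
$W_y$ is a log canonical centre of $(W,\Gamma+q^*\Sigma)$. By \eqref{e_slack},
$R''$ has multiplicity zero along every log canonical place of this pair. Each
of these is therefore a log canonical place of $(Z''\times\PP^n,B''\times\PP^n)$.
Thus, every log canonical centre of $(W,\Gamma+q^*\Sigma)$ is of the form
$S\times\PP^n$, where $S\subset Z$ is the image of a log canonical centre of
$(Z'',B'')$.

We claim that if such an $S$ meets $Z_y$ then it contains $Z_y$. Otherwise,
there is a Cartier divisor $G\ge0$ on $Z$ which contains $S$ but not $Z_y$.
Since $(X_y,\Delta_y)$ is klt, Theorem \ref{t_criterion} implies that
$(X,\Delta+\delta g^*G+f^*\Sigma)$ is log canonical around $X_y$ for
$0<\delta\ll 1$. This contradicts (2) of Theorem \ref{t_cbf}, and the claim
follows.

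Hence, $W_y$ is a minimal log canonical centre and, in particular, it is normal.
Moreover, if $G\ge0$ is any Cartier divisor on $W$ which does not contain $W_y$,
then $(W,\Gamma+\delta G+q^*\Sigma)$ is log canonical around $W_y$ for
$0<\delta\ll1$. By Theorem \ref{t_criterion}, so is
$(W_y,\Gamma_y+\delta G|_{W_y})$. Thus, $(W_y,\Gamma_y)$ is klt.
\end{proof}

\begin{proposition}\label{p_moduli}
Let $f\colon (X,\Delta)\to Y$ be a good family.

Then $L+f^*A$ is semi-ample for every ample $\QQ$-divisor $A$ on $Y$. Moreover,
there exist surjective morphisms $\tau_1\colon Y_1\to Y$ and
$h_1\colon Y_1\to T_1$ of normal projective varieties, with $\tau_1$ finite, an
open set $T_1^\circ\supset h_1(\tau_1^{-1}(U))$ and an ample $\QQ$-divisor $H$
on $T_1$ such that
\begin{enumerate}
\item for every sufficiently large and divisible $N$, the bundle $\tau_1^*E_N$
is a direct summand of $h_1^*\mathcal G_N$, for some vector bundle
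$\mathcal G_N$ on $T_1$; and
\item if we denote by the same letters the pull-backs of $L$ and $H$ to
$X\times_YY_1$, then $\BB(L-H)$ is disjoint from the preimage of $T_1^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Theorem \ref{t_ksba} to the stable family of Proposition
\ref{p_stable}. Restricting $K_{W/Y}+\Gamma$ to $Z\times\{x\}$, for a point
$x\in\PP^n$, we see that $L_Z$ is nef. As it is also $p$-ample, $L_Z+p^*A$ is
ample and the first assertion follows.

Let $\tau_1$, $h_1$ and $q_1\colon (W_1,\Gamma_1)\to T_1$ be as in (2) of
Theorem \ref{t_ksba}. Let $T_1^\circ$ be the locus of klt fibres of $q_1$ and
let $L_1:=K_{W_1/T_1}+\Gamma_1$. If $N$ is sufficiently large and divisible then
$\mathcal G_N:=q_{1*}\OO_{W_1}(NL_1)$ is locally free and commutes with base
change. Thus,
\[
h_1^*\mathcal G_N\simeq\tau_1^*E_N\otimes H^0(\PP^n,\OO(N/\ell))
\]
and (1) follows.

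Let $H_1$ be an ample divisor on $T_1$ and let $S\subset W_1$ be a subvariety
which meets $q_1^{-1}(T_1^\circ)$. We claim that $(L_1-\epsilon q_1^*H_1)|_S$ is
pseudo-effective for some $\epsilon>0$. This is clear if $q_1(S)$ is a point.
Otherwise, the pull-back of $q_1$ to a resolution of $q_1(S)$ has maximal
variation and klt general fibre. By (3) of Theorem \ref{t_ksba}, for suitable
$a$ and $N$, the pull-back of $aNL_1-q_1^*H_1$ to this family has no base points
on a general fibre. As $S$ dominates $q_1(S)$, the claim follows.

By Lemma \ref{l_null}, $\BB_+(L_1)$ is disjoint from $q_1^{-1}(T_1^\circ)$.
Hence, so is $\BB(L_1-q_1^*H)$, where $H:=\epsilon H_1$ and $\epsilon>0$ is a
sufficiently small rational number. Finally, $L$ is $\QQ$-linearly equivalent to
the pull-back of $L_1$ by
\[
X\times_YY_1\longrightarrow (Z\times\{x\})\times_YY_1\longrightarrow W_1 .
\]
Thus, (2) follows.
\end{proof}

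\subsection{Descent of vector bundles}

\begin{definition}
Let $E$ and $G$ be vector bundles on a variety $Y$ and let $k\ge 1$. A
homomorphism $\mu\colon\Sym^kE\to G$ is {\bf non-degenerate} if $\mu(v^k)\ne0$
for every closed point $y\in Y$ and every non-zero vector $v$ in the fibre of
$E$ at $y$.
\end{definition}

\begin{example}\label{e_power}
For a good family, the multiplication map $\Sym^kE_m\to E_{km}$ is
non-degenerate. Indeed, by Lemma \ref{l_basechange}, a non-zero vector $v$ is a
section of the Cohen--Macaulay sheaf $\OO_X(mL)|_{X_y}$. It is therefore
non-zero at some generic point of $X_y$. At this point $X_y$ is reduced and the
sheaf is invertible, and so $v^k\ne0$.
\end{example}

\begin{lemma}\label{l_curve}
Let $E$ be a vector bundle of rank $e\ge 1$ on a smooth projective curve $C$ and
let $\mu\colon\Sym^kE\to\OO_C^{\oplus r}$ be non-degenerate.

Then $\deg E\le 0$. If $\deg E=0$, then $E$ becomes trivial on a finite cover
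of $C$.
\end{lemma}

\begin{proof}
Let $P=\PP(E^*)$ be the bundle of lines in $E$ and let $\xi=\xi_{E^*}$. The
components of $\mu$ are sections of $k\xi$ without common zeroes. They define a
morphism $\phi\colon P\to\PP^{r-1}$ which is finite on the fibres of $P\to C$.
In particular, $-\deg E=\xi^e\ge 0$.

If $\deg E=0$ then $\phi$ is not generically finite. Thus, every point of $P$
lies on a curve contracted by $\phi$. Such a curve dominates $C$ and $k\xi$ is
trivial on it. On a finite cover of $C$, it defines a trivial line subbundle of
$E$. By choosing $e$ linearly independent points in one fibre of $P$, we obtain
a finite cover $\nu\colon C'\to C$ and an injection
$\OO_{C'}^{\oplus e}\to\nu^*E$. As both bundles have degree zero, this is an
isomorphism.
\end{proof}

\begin{proposition}\label{p_descent}
Let $h_1\colon Y_1\to T_1$ be a surjective morphism of normal projective
varieties. Let $E\neq 0$ be a nef vector bundle on $Y_1$, let $\mathcal G$ be a
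vector bundle on $T_1$ and let $\mu\colon\Sym^kE\to h_1^*\mathcal G$ be
non-degenerate.

Then there exist a commutative diagram of surjective morphisms of normal
projective varieties
\[
\begin{tikzcd}
Y' \arrow[r, "\alpha"] \arrow[d, "h"'] & Y_1 \arrow[d, "h_1"]\\
T \arrow[r, "\beta"] & T_1
\end{tikzcd}
\]
where $\alpha$ and $\beta$ are finite, and a nef vector bundle $\mathcal E$ on
$T$ such that $\alpha^*E\simeq h^*\mathcal E$.
\end{proposition}

\begin{proof}
Let $e$ be the rank of $E$. In the total space of the vector bundle
$\mathcal Hom(\Sym^k\OO_{T_1}^{\oplus e},\mathcal G)$, let $R$ be the open set
of non-degenerate homomorphisms. The group $\GL_e$ acts on $R$ over $T_1$.

We claim that this action is proper. Let $\Omega$ be a discrete valuation ring
with fraction field $K$, let $\mu_1,\mu_2\in R(\Omega)$ and let
$\gamma\in\GL_e(K)$ be such that $\mu_2=\mu_1\circ\Sym^k\gamma$. Then $\mu_1$
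and $\mu_2$ lie over the same $\Omega$-point of $T_1$. The lattices $\Omega^e$
and $\mathcal G\otimes\Omega$ define norms on the corresponding $K$-vector
spaces. Non-degeneracy at the closed point gives $\|\mu_i(v^k)\|=\|v\|^k$ for
all $v\in K^e$. Thus, $\|\gamma v\|=\|v\|$ for all $v$, i.e.
$\gamma\in\GL_e(\Omega)$, as claimed.

It follows that the stack $\mathcal S=[R/\GL_e]$ has finite diagonal. By
\cite[Theorem 2.7]{EHKV01}, there is a finite surjective morphism
$S\to\mathcal S$ from a scheme, which is separated because $\mathcal S$ is. The
pair $(E,\mu)$ defines a morphism $Y_1\to\mathcal S$ over $T_1$. Let $Y'$ be the
normalisation of a component of $Y_1\times_{\mathcal S}S$ which dominates $Y_1$,
and let $T$ be the normalisation of its image in $S$. Then $\alpha$ is finite
and $T$ is complete. Let $(\mathcal E,\mu_T)$ be the pull-back to $T$ of the
universal pair on $\mathcal S$. We have $\alpha^*E\simeq h^*\mathcal E$ and,
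since $h$ is surjective, $\mathcal E$ is nef.

It remains to show that $\beta$ is finite, which also implies that $T$ is
projective. Suppose not, and let $C\to T$ be a non-constant morphism from a
smooth projective curve whose image is contracted by $\beta$. Then $\mathcal G$
pulls back to a trivial bundle on $C$, and $\deg\mathcal E|_C\ge0$. By Lemma
\ref{l_curve}, after replacing $C$ by a finite cover, we may assume that
$\mathcal E|_C$ is trivial. Then $\mu_T|_C$ is constant, and so
$C\to\mathcal S$ factors through a point. Since $T\to\mathcal S$ is finite,
$C\to T$ is constant, a contradiction.
\end{proof}

\subsection{A lower bound for quotients}
The next Lemma is a variant of Viehweg's fibre product argument
\cite{Viehweg83}, combined with Castelnuovo--Mumford regularity as in
\cite{PS14,Fujino16}.

\begin{lemma}\label{l_quotient}
Let $f\colon (X,\Delta)\to Y$ be a good family and let $m\ge1$ be such that
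$m\Delta$ is integral. Let $P$ be a $\QQ$-divisor on $Y$ and let $V\subset Y$ be
an open set such that $\BB(L-f^*P)$ is disjoint from $f^{-1}(V)$. Let
$\nu\colon C\to Y$ be a morphism from a smooth projective curve whose image
meets $V$, and let $Q$ be a quotient line bundle of $\nu^*E_m$.

Then $\deg Q\ge (m-1)\deg\nu^*P$.
\end{lemma}

\begin{proof}
Let $s>0$ be such that $sP$ is integral. Let $f_s\colon (X_s,\Delta_s)\to Y$ be
the $s$-fold fibre product and let $L_s:=K_{X_s/Y}+\Delta_s$. For $k\ge m$
sufficiently divisible, $|k(L_s-sf_s^*P)|$ has no base points over $V$. If $G$
is a general member, then $(X_s,\Delta_s+\frac{m-1}kG)$ is klt over $V$.

Let $\rho\colon\tilde X\to X_s$ be a log resolution of this pair and of a
divisor representing $mL_s$, and let $\tilde f:=f_s\circ\rho$. We write
\[
K_{\tilde X}+\tilde\Delta=\rho^*\Big(K_{X_s}+\Delta_s+\frac{m-1}kG\Big)
\qquad\text{and}\qquad
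\tilde D:=\lceil m\rho^*L_s-\tilde\Delta\rceil .
\]
Then $\rho_*\tilde D\le mL_s$. Over $V$, the coefficients of $\tilde\Delta$ are
less than one, and so $\tilde D\ge\lfloor m\rho^*L_s\rfloor$. By Lemma
\ref{l_basechange}, we obtain an inclusion
\[
\mathcal H:=\tilde f_*\OO_{\tilde X}(\tilde D)\subset E_m^{\otimes s}
\]
which is an equality over $V$. Moreover,
\[
\tilde D\sim_\QQ K_{\tilde X/Y}+\Phi+s(m-1)\tilde f^*P,
\]
where $\Phi$ has snc support and coefficients in $[0,1)$.

Let $A$ be a very ample divisor on $Y$. Koll\'ar's vanishing theorem
\cite[Theorem 10.19]{Kollar95} implies that
\[
H^i\big(Y,\mathcal H\otimes\OO_Y(K_Y-s(m-1)P+jA)\big)=0
\qquad\text{for all } i,j>0.
\]
Let $A':=K_Y+(\dim Y+1)A$. By Castelnuovo--Mumford regularity,
$\mathcal H\otimes\OO_Y(A'-s(m-1)P)$ is globally generated. Thus,
$Q^{\otimes s}\otimes\nu^*\OO_Y(A'-s(m-1)P)$ has a non-zero section, and
\[
\deg Q\ge (m-1)\deg\nu^*P-\frac1s\deg\nu^*A'.
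\]
As $A'$ does not depend on $s$, the Lemma follows.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{t_divisor}]
We use the notation of Proposition \ref{p_moduli}. Since $H$ is ample, the
stable base locus of $L$ on $X\times_YY_1$ is contained in $\BB(L-H)$, and so it
is disjoint from the preimage of $U$. We conclude by Lemma \ref{l_norm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}]
By Lemma \ref{l_basechange}, $E_m$ is locally free. Let $A$ be an ample divisor
on $Y$. By Proposition \ref{p_moduli}, we may apply Lemma \ref{l_quotient} with
$V=Y$ and $P=-\delta A$, for every rational $\delta>0$. Thus, $E_m$ is nef.

Let $\tau_1$, $h_1$, $T_1^\circ$ and $H$ be as in Proposition \ref{p_moduli},
and let $N=km$ be sufficiently large and divisible. By Example \ref{e_power},
the composition
\begin{equation}\label{e_mu}
\Sym^k\tau_1^*E_m\longrightarrow\tau_1^*E_N\longrightarrow h_1^*\mathcal G_N
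\end{equation}
is non-degenerate. We apply Proposition \ref{p_descent} to $\tau_1^*E_m$, and we
obtain $\alpha$, $\beta$, $h\colon Y'\to T$ and $\mathcal E$. Let
$\tau:=\tau_1\circ\alpha$. Then (1) holds.

We now prove (2). Let $T^\circ:=\beta^{-1}(T_1^\circ)$ and $H_T:=\beta^*H$. Then
$T^\circ$ contains $h(\tau^{-1}(U))$ and, since $\beta$ is finite, $H_T$ is
ample. Let $\psi\colon\PP(\mathcal E)\to T$ be the projection and let
\[
\eta:=\xi_{\mathcal E}-(m-1)\psi^*H_T .
\]
We claim that $\eta\cdot C_0\ge0$ for every curve $C_0\subset \PP(\mathcal E)$
which meets $\psi^{-1}(T^\circ)$.

Let $\tilde Y\to Y'$ be a projective resolution and let
$\tilde h\colon\tilde Y\to T$ be the induced morphism. By Lemma
\ref{l_basechange}, the base change of $f$ to $\tilde Y$ is a good family whose
$m$-th direct image is $\tilde h^*\mathcal E$. By (2) of Proposition
\ref{p_moduli}, it satisfies the assumptions of Lemma \ref{l_quotient} with
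$P=\tilde h^*H_T$ and $V=\tilde h^{-1}(T^\circ)$. Since $\tilde h$ is
surjective, there is a morphism $C\to\PP(\tilde h^*\mathcal E)$ from a smooth
projective curve which maps onto $C_0$. It corresponds to a morphism
$\nu\colon C\to\tilde Y$ whose image meets $V$, and to a quotient line bundle of
$\nu^*\tilde h^*\mathcal E$. Thus, Lemma \ref{l_quotient} implies the claim.

Let $S\subset\PP(\mathcal E)$ be a subvariety which meets $\psi^{-1}(T^\circ)$.
Then $\eta$ is non-negative on every curve through a general point of $S$. By
\cite{BDPP13}, applied on a resolution of $S$, the divisor $\eta|_S$ is
pseudo-effective. Since $m\ge2$, Lemma \ref{l_null} implies that $\mathcal E$ is
ample over $T^\circ$. Thus, (2) follows.

In particular, $\tau^*E_m$ is semi-ample over $\tau^{-1}(U)$, and Lemma
\ref{l_norm} implies that $E_m$ is semi-ample over $U$. If $U=Y$ then
$T^\circ=T$, and so $\mathcal E$ is ample.
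\end{proof}

\begin{lemma}\label{l_mmp}
Let $f\colon X\to Y$ be as in Theorem \ref{t_smooth}.

Then there exists a good family $f^+\colon X^+\to Y$, with zero boundary, such
that
\begin{enumerate}
\item $f^+_*\OO_{X^+}(mK_{X^+/Y})\simeq f_*\omega_{X/Y}^{\otimes m}$ for all
$m\ge1$; and
\item every fibre $X^+_y$ has canonical singularities and is birational to
$X_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 2.12 and Corollary 2.9]{HX13}, a $K_X$-MMP over $Y$ with
scaling terminates with a model $X^+$ whose canonical divisor is semi-ample over
$Y$. Clearly, (1) holds.

Let $y$ and $\Sigma$ be as in Theorem \ref{t_criterion}. This MMP is also a
$(K_X+f^*\Sigma)$-MMP, and so $(X^+,f^{+*}\Sigma)$ is dlt around $X^+_y$. By
\cite[Proposition 2.18]{ACSS21}, $f^+$ is equidimensional and
$X^+\dashrightarrow X$ is an isomorphism at every generic point of $X^+_y$.
Since $X^+$ is Cohen--Macaulay, $f^+$ is flat, and hence locally stable.
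Moreover, $X_y^+$ is irreducible and birational to $X_y$. It is normal, being a
log canonical centre of a dlt pair. The discrepancies of $(X,f^*\Sigma)$ do not
decrease along the MMP. By adjunction, the discrepancies of $X^+_y$ are at least
those of the smooth variety $X_y$. Thus, (2) follows.
\end{proof}

\begin{proof}[Proof of (1) of Theorem \ref{t_smooth}]
Apply Theorem \ref{t_main} to the family of Lemma \ref{l_mmp}, all of whose
fibres are klt.
\end{proof}

\section{Applications}

\subsection{Ampleness and birational isotriviality}
We say that $f$ is {\bf birationally isotrivial} over a curve $C_0\subset Y$ if,
for some finite cover $C\to C_0$ by a smooth curve, $X\times_YC$ is birational
over $C$ to a product.

\begin{proof}[Proof of (2) of Theorem \ref{t_smooth}]
By invariance of plurigenera \cite{Siu02}, the bundles
$E_j=f_*\omega_{X/Y}^{\otimes j}$ commute with base change. They are birational
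invariants of smooth varieties over a fixed base. Thus, if $f$ is birationally
isotrivial over $C_0$, then $E_m$ becomes trivial on a finite cover of $C_0$,
and so it is not ample.

Conversely, assume that $E_m$ is not ample. We use the notation of the proof of
Theorem \ref{t_main}, applied to the family of Lemma \ref{l_mmp}. Since
$\mathcal E$ is ample, $h$ is not finite. Hence, there is a non-constant
morphism $C\to Y_1$ from a smooth projective curve whose image is contracted by
$h_1$. The non-degenerate homomorphism \eqref{e_mu} exists with any $j\ge 1$ in
place of $m$. Thus, Lemma \ref{l_curve} implies that $\deg E_j|_C\le0$ for all
$j\ge1$.

By Lemma \ref{l_mmp}, the fibres of $X\times_YC\to C$ admit good minimal models.
By \cite[Theorem 1.1]{Kawamata85}, if this family were not birationally
isotrivial, then some $E_j|_C$ would have positive degree. The result follows.
\end{proof}

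\subsection{Families of stable curves}
We now show that the open set $U$ in Theorem \ref{t_main} cannot be enlarged in
general. The case of separating nodes below is Keel's example
\cite[Section 3]{Keel99}.

\begin{proposition}\label{p_curves}
Let $g\ge3$ and $m\ge2$. Let $f\colon X\to Y$ be the family of stable curves
induced by a surjective morphism $Y\to\overline{\mathcal M}_g$ from a smooth
projective variety.

Then every node of every fibre of $f$ belongs to $\BB(K_{X/Y})$. In particular,
$f_*\omega_{X/Y}^{\otimes m}$ is semi-ample over an open set $V$ if and only if
$f$ is smooth over $V$.
\end{proposition}

\begin{proof}
The sheaf $\omega_{X/Y}^{\otimes m}$ is a quotient of $f^*E_m$. This defines a
morphism $X\to\PP(E_m)$ over $Y$, which sends $\BB(K_{X/Y})$ into
$\BB(\xi_{E_m})$. Thus, the second assertion follows from the first and from
Theorem \ref{t_main}.

By Lemma \ref{l_norm}, it is enough to prove the first assertion on the coarse
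space of the universal curve. Since base loci are closed, we only need to
consider the node of a curve with exactly one node. As $g\ge3$, one of its
branches lies on a component $C$ of the normalisation of genus at least two.

Let $S=C$ if the node is separating and let $S=C\times C$ otherwise. Let
$\mathcal C\to S$ be the family of stable one-pointed, resp. two-pointed, curves
obtained by moving the marked points on $C$. Thus, $\mathcal C$ is $C\times C$,
resp. the blow up of $C\times C\times C$ along the small diagonal. Let $\sigma$
be the first section and let $\mathcal I$ be its ideal sheaf. We obtain a family
of stable curves of genus $g$ by attaching the other component along $\sigma$,
resp. by gluing the two sections. Near $\sigma$, its dualising sheaf pulls back
to $\mathcal L:=\omega_{\mathcal C/S}(\sigma)$, which is trivial on $\sigma$.

Suppose that one of the nodes along $\sigma$ is not in the stable base locus.
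Then some power of $\mathcal L$ has a section near $\sigma$ which is not
identically zero on $\sigma$. It vanishes nowhere on $\sigma$, and so
$\mathcal L$ is torsion on the first infinitesimal neighbourhood $2\sigma$. As
$2\sigma$ retracts onto $\sigma$, the kernel of
$\operatorname{Pic}(2\sigma)\to\operatorname{Pic}(\sigma)$ is the vector space
$H^1(S,\mathcal I/\mathcal I^2)$. Thus, it is enough to show that the class $c$
of $\mathcal L$ in this space is non-zero.

Let $t$ be a local coordinate on $C$, let $a$ and $b$ denote the marked points
and let $z=t-t(a)$. The relative differential $dz/z$ generates $\mathcal L$ near
$\sigma$. This remains true where $a=b$, since there $w=z/(t(b)-t(a))$ is a
relative coordinate vanishing on $\sigma$, and $dw/w=dz/z$. If $t'=\varphi(t)$
is another coordinate then
\[
\frac{dz'}{z'}=\Big(1+\frac{\varphi''}{2\varphi'}(t(a))\,z+O(z^2)\Big)\frac{dz}z .
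\]
Hence, $c$ is the image of the class $c_0\in H^1(C,\omega_C)$ of the cocycle
$\frac12d\log\varphi'$. This class is a non-zero multiple of $c_1(\omega_C)$,
and so $c_0\ne0$. If $S=C$ then $\mathcal I/\mathcal I^2=\omega_C$ and $c=c_0$,
and we are done.

If $S=C\times C$ then $\mathcal I/\mathcal I^2=\mathrm{pr}_1^*\omega_C(D)$,
where $D$ is the diagonal. Thus, $c$ is the image of $\mathrm{pr}_1^*c_0$ in the
exact sequence
\[
H^0(D,\OO_D)\longrightarrow H^1(S,\mathrm{pr}_1^*\omega_C)
\longrightarrow H^1(S,\mathrm{pr}_1^*\omega_C(D)).
\]
The image of the first map is spanned by the projection of
$c_1(D)\in H^1(S,\Omega^1_S)$. This projection has a non-zero K\"unneth
component in $H^0(C,\omega_C)\otimes H^1(C,\OO_C)$, whereas the non-zero class
$\mathrm{pr}_1^*c_0$ does not. Thus, $c\ne0$.
\end{proof}

\subsection{Counterexamples}
We conclude by recalling why the remaining hypotheses of Theorem \ref{t_main}
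are needed.

\begin{example}
Theorem \ref{t_main} does not hold for $m=1$. Indeed, if $Y$ is a curve then $T$
is a point or a curve. In either case, a nef bundle on $T$ which is ample over a
non-empty open set is ample, by the Nakai--Moishezon criterion. Thus, the
conclusion of the Theorem would imply that $f_*\omega_{X/Y}$ is semi-ample. This
fails for the semi-stable fibred surfaces of \cite{CD17}.
\end{example}

\begin{example}
If no fibre is klt, then $E_m$ need not be semi-ample over any non-empty open
set. Let $C$ be a curve of genus at least two, let $f\colon C\times C\to C$ be a
projection and let $\Delta$ be the diagonal. By the computation above, $\Delta$
is contained in $\BB(L)$. For $m\ge2$, the sheaf $\OO_{C\times C}(mL)$ is a
quotient of $f^*E_m$, and so $\BB(\xi_{E_m})$ dominates $C$.
\end{example}

\end{document}
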